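\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mtheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ve}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\lra}{\longrightarrow}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
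\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ric}{Ric}

\title{Quantitative estimates for Gromov's waist inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gromov's waist inequality is the counterpart in codimension $k$ of the Gaussian isoperimetric inequality. We prove that it is stable: every continuous map $\R^n \lra \R^k$ has a fiber whose distance from a linear subspace is bounded by the square root of its deficit. The order is optimal and the constant does not depend on $n$. For $k \ge 2$ this appears to be the first stability estimate for the waist inequality. The proof runs a weak mean curvature flow from a suitable fiber and studies the squared distance from the flow by the Hermite decomposition. As applications we obtain a quantitative waist inequality on the sphere, and a volume gap for minimal submanifolds of spheres that depends only on the codimension.
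\end{abstract}

\section{Introduction}

A sharp geometric inequality comes with two further questions: which objects attain equality (\emph{rigidity}), and how far from them an object with a small deficit can be (\emph{stability}). For inequalities that hold in all dimensions with the same constant, one wants a stability estimate that has the optimal order in the deficit and is also independent of the dimension. Such an estimate cannot come from a compactness argument in a fixed dimension.

For isoperimetry in the Gaussian space $(\R^n,\gamma^n)$, where $\gamma^n:=(2\pi)^{-n/2}\e^{-|x|^2/2}\,dx$, this goal was reached by Barchiesi--Brancolini--Julin \cite{BBJ}, after \cite{CFMP,MN,El}. A set of volume $\theta$ whose perimeter exceeds that of a half-space by $\delta$ differs from some half-space by at most $C(\theta)\sqrt{\delta}$ in measure. A version for the volume of $r$-neighborhoods is in \cite{BJ}. On weighted Riemannian manifolds with $\Ric_\infty \ge 1$, Mai--Ohta \cite{MO1,MO2} proved a dimension-free quantitative form of the Bakry--Ledoux inequality \cite{BL}, using Klartag's needle decomposition \cite{Kl1} in the spirit of \cite{CMM}. They singled out the optimal order of $\delta$ as an open problem. See \cite{BF} for related spectral estimates.

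All of these results concern hypersurfaces. In higher codimension, the role of the isoperimetric inequality is played by the \emph{waist inequality} of Gromov \cite{Gr} (see also \cite{Me,KV,Kl2}). Write $B(Z,r)$ for the open $r$-neighborhood of $Z$, and put $v_k(r):=\gamma^k(B(0,r))$. Gromov's theorem says that, for $k \le n$, every continuous map $f:\R^n \lra \R^k$ has a fiber $Z=f^{-1}(y)$ with
\begin{equation}\label{eq:waist}
\gamma^n\big( B(Z,r) \big) \ge v_k(r) \qquad \text{for all } r>0.
\end{equation}
Linear subspaces of codimension $k$ give equality. For $k=1$, \eqref{eq:waist} follows from the isoperimetric inequality at volume $1/2$. For $k \ge 2$ we know of no stability estimate, even with a constant depending on $n$.

The codimension one methods do not carry over. A fiber does not bound a set, so there is no characteristic function to symmetrize or to evolve by the heat semigroup. The fiber in \eqref{eq:waist} is produced by a topological argument, not by minimization. Moreover, the natural vector-valued version of the needle decomposition, proposed in \cite[Section~6]{Kl1}, fails to balance mass \cite{Ci}.

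In this article we prove the stability of \eqref{eq:waist} in every codimension. For a closed set $Z \subset \R^n$, define the \emph{deficits}
\[ \delta_r(Z):=\frac{\gamma^n(B(Z,r))}{v_k(r)}-1 \quad (r>0), \qquad
 \delta_0(Z):=\liminf_{r \to 0}\delta_r(Z). \]
Thus $1+\delta_0(Z)$ is the Gaussian lower Minkowski content of $Z$, normalized to be $1$ for a linear subspace. For a linear subspace $L$, let $\gamma_L$ be its standard Gaussian measure.

\begin{mtheorem}[Theorem~\ref{th:main}]
Let $1 \le k \le n$ and let $f:\R^n \lra \R^k$ be continuous. Then there are a fiber $Z$ of $f$ satisfying \eqref{eq:waist} and a linear subspace $L$ of codimension $k$ such that
\[ \int_L d(x,Z) \,\gamma_L(dx) \le C(k)\sqrt{\delta_0(Z)} \]
and, whenever $0<r \le R$ and $\delta_r(Z) \le 1$,
\[ \gamma^n\big( B(Z,r) \,\triangle\, B(L,r) \big) \le C(k,R)\frac{v_k(r)}{r}\sqrt{\delta_r(Z)}. \]
The constants do not depend on $n$.
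\end{mtheorem}

No regularity of $f$ beyond continuity is assumed, and the square root is optimal in both estimates (Remark~\ref{rm:main}(a)). In particular, if no fiber of $f$ has a positive deficit at one radius $r>0$, then some fiber is a linear subspace (Corollary~\ref{cr:rigid}). We work in the model spaces only, and do not treat general weighted manifolds.

There are two applications on the unit sphere $\Sph^n$. The first is a quantitative form of the waist inequality for the $(n-k)$-dimensional content of fibers (Theorem~\ref{th:sphere}). The second concerns minimal submanifolds (Theorem~\ref{th:gap}): there is $\eta(k)>0$ such that, \emph{in every dimension $n$}, a closed minimal submanifold $\Sigma \subset \Sph^n$ of codimension $k$ with
\[ \vol(\Sigma) \le \big( 1+\eta(k) \big)\vol(\Sph^{n-k}) \]
is totally geodesic. The classical gap of Cheng--Li--Yau \cite{CLY} decays as the dimension grows. A dimension-free bound for topologically nontrivial area-minimizing hypercones is due to Ilmanen--White \cite{IW}.

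The proof of Main Theorem has two parts. We first find a fiber from which a weak mean curvature flow starts and survives long enough. This uses Gromov's Borsuk--Ulam theorem for binary trees, applied to martingales instead of convex partitions. The notion of flow is that of Ambrosio--Soner \cite{AS}, and its relation to martingales with degenerate covariance goes back to Soner--Touzi \cite{ST}. Klartag \cite{Kl3} used such martingales to bound tubes around complex-analytic sets.

In the second part, half the squared distance from the flow, denoted by $u$, takes the place of the guiding function in \cite{MO1}. It satisfies $|\nabla u|^2=2u$, and a small deficit forces its distribution to be nearly that of the model. As in \cite{MO1}, the key is then a reverse Poincar\'e inequality. Here it holds at the second eigenvalue of the Ornstein--Uhlenbeck operator, and shows that $u$ is nearly quadratic. We pass from a rough estimate to the sharp one through a spectral gap, following the general scheme of \cite{BE}.

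Section~\ref{sc:prel} collects the tools. The flow is constructed in Section~\ref{sc:flow}. Section~\ref{sc:dist} draws the first consequences of a small deficit, and Section~\ref{sc:quad} contains the core estimate (Proposition~\ref{pr:core}). Main Theorem is proved in Section~\ref{sc:main}, and Section~\ref{sc:sph} gives the applications.

\section{Preliminaries}\label{sc:prel}

We fix $1 \le k \le n$ and write $\gamma:=\gamma^n$. The symbols $\E$ and $\|\cdot\|_p$ denote the integral and the $L^p$-norm for $\gamma$. The letters $c,C$ denote positive constants depending only on $k$, unless further parameters are shown. For a matrix, $|A|$ is the Hilbert--Schmidt norm.

\subsection{Hermite decomposition}

Let $\Delta_\gamma:=\Delta-\langle x,\nabla \rangle$, and let
\[ P_tF(x):=\int F(\e^{-t}x+\sigma_t x') \,\gamma(dx'), \qquad \sigma_t:=\sqrt{1-\e^{-2t}}, \]
be the Ornstein--Uhlenbeck semigroup. It is symmetric on $L^2(\gamma)$. We write $F=\sum_{j \ge 0}F^{(j)}$ for the orthogonal decomposition with $\Delta_\gamma F^{(j)}=-jF^{(j)}$. Then
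\[ \|\nabla F\|_2^2=\sum_j j\|F^{(j)}\|_2^2, \qquad \|F\|_{H^1}^2:=\|F\|_2^2+\|\nabla F\|_2^2. \]
We have $F^{(0)}=\E F$ and $F^{(1)}=\langle \E[xF],x \rangle$. Moreover $F^{(2)}=q_A$ for a symmetric matrix $A$, where
\[ q_A(x):=\frac12\big( \langle Ax,x \rangle-\tr A \big), \qquad \|q_A\|_2^2=\frac12|A|^2, \qquad \|\nabla q_A\|_2=|A|. \]
A polynomial $p$ of degree at most $2$ satisfies $\|p\|_4 \le 3\|p\|_2$ by hypercontractivity (see \cite[Chapter~5]{Ja}). By H\"older's inequality,
\begin{equation}\label{eq:L1L2}
\|p^{(2)}\|_2 \le \|p\|_2 \le 9\|p\|_1.
\end{equation}

\subsection{The radial model}

For a function $\varphi$ on $[0,\infty)$, put
\[ P_t\varphi(\rho):=\int_{\R^k} \varphi\big( |\e^{-t}\rho e_1+\sigma_t\zeta| \big) \,\gamma^k(d\zeta). \]
If $\Pi$ is an orthogonal projection of rank $k$, we set
\[ \rho_\Pi(x):=|\Pi x|, \qquad u_\Pi:=\frac12\rho_\Pi^2=\frac k2+q_\Pi. \]
Then $P_t[\varphi(\rho_\Pi)]=(P_t\varphi)(\rho_\Pi)$, and
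\begin{equation}\label{eq:model}
\Delta_\gamma u_\Pi=k-2u_\Pi, \qquad |\nabla u_\Pi|^2=2u_\Pi, \qquad \E u_\Pi=\Var(u_\Pi)=\frac k2.
\end{equation}
We will use two families of profiles,
\[ \varphi_r:=\frac{\one_{[0,r)}}{v_k(r)}, \qquad
 g_t(\rho):=\sigma_t^{-k}\e^{-a_t\rho^2/2}, \quad \text{where } a_t:=\frac{1}{\e^{2t}-1}. \]
The function $g_t(|\cdot|)$ is the density, with respect to $\gamma^k$, of the centered Gaussian measure of covariance $\sigma_t^2I$. Hence $P_tg_s=g_{s+t}$ and $\E g_t(\rho_\Pi)=1$.

\begin{lemma}[Slope of $P_t\varphi_r$]\label{lm:slope}
For $r,t,\rho>0$, we have
\[ \e^{-r^2/(2\sigma_t^2)}|g_t'(\rho)| \le -(P_t\varphi_r)'(\rho)
 \le \e^{r^2/2}\cosh\bigg( \frac{\e^{-t}r\rho}{\sigma_t^2} \bigg)|g_t'(\rho)|. \]
\end{lemma}

\begin{proof}
Put $\bar\rho:=\e^{-t}\rho$, $\sigma:=\sigma_t$ and $B_r:=B(0,r) \subset \R^k$. By the divergence theorem and the symmetry $z \mapsto -z$,
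\[ -(P_t\varphi_r)'(\rho)=\frac{\e^{-t}\e^{-(r^2+\bar\rho^2)/(2\sigma^2)}}{v_k(r)(2\pi\sigma^2)^{k/2}}
 \int_{\del B_r} \sinh\Big( \frac{\bar\rho z_1}{\sigma^2} \Big) \frac{z_1}{r} \,d\cH^{k-1}. \]
Now use $s \le \sinh s \le s\cosh s$ for $s \ge 0$, together with $\int_{\del B_r}z_1^2/r \,d\cH^{k-1}=|B_r|$ and $\e^{-r^2/2}|B_r| \le (2\pi)^{k/2}v_k(r) \le |B_r|$.
\end{proof}

\subsection{A Borsuk--Ulam theorem for trees}

Let $d_1,\dots,d_\ell \ge 1$, and equip $\Omega:=\{\pm1\}^\ell$ with the uniform probability measure, whose expectation is denoted by $\bE$. A \emph{tree} is a family $\xi=(\xi_1,\dots,\xi_\ell)$ of maps $\xi_j:\Omega \lra \Sph^{d_j}$ of the form
\begin{equation}\label{eq:tree}
\xi_j(\omega)=\omega_j\,\hat\xi_j(\omega_1,\dots,\omega_{j-1}).
\end{equation}
The following is a variant of the lemma used in \cite{Gr,Me}. We include the parity argument.

\begin{lemma}[Borsuk--Ulam for trees]\label{lm:BU}
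Let $F_j:\prod_i\Sph^{d_i} \lra \R^{d_j}$ be continuous for $1 \le j \le \ell$. Then there is a tree $\xi$ such that, for all $j$,
\[ \bE[F_j(\xi) \,|\, \omega_1,\dots,\omega_j]=\bE[F_j(\xi) \,|\, \omega_1,\dots,\omega_{j-1}]. \]
\end{lemma}

\begin{proof}
The trees form the closed manifold $X=\prod_j(\Sph^{d_j})^{2^{j-1}}$. Let $\mathcal{V}$ be the vector space of families of the form \eqref{eq:tree} whose $j$-th member takes values in $\R^{d_j}$. Then $\dim\mathcal{V}=\dim X$.

Consider the group $\mathsf{G}$ of bijections $\tau$ of $\Omega$ of the form $(\tau\omega)_j=\omega_j\tau_j(\omega_1,\dots,\omega_{j-1})$ with $\tau_j=\pm1$. It has order $2^{2^\ell-1}$ and acts on $X$ and $\mathcal{V}$ by composition. The action on $X$ is free. Indeed, if $j$ is the first index with $(\tau\omega)_j \ne \omega_j$, then $\xi_j(\tau\omega)=-\xi_j(\omega)$.

Since $\mathsf{G}$ preserves the measure and the filtration, the differences of the two sides in the statement define an equivariant map $X \lra \mathcal{V}$. This is a section of the vector bundle $(X \times \mathcal{V})/\mathsf{G}$ over $X/\mathsf{G}$. Another section is obtained by deleting the last coordinate of each $\xi_j$. It vanishes exactly when all the $2^\ell-1$ vectors $\hat\xi_j(\cdot)$ are poles. These zeros are nondegenerate and form a single orbit. Hence the top Stiefel--Whitney number of the bundle is nonzero, and every continuous section has a zero.
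\end{proof}

\section{A flow starting from a fiber}\label{sc:flow}

We use the following weak form of the motion of an $(n-k)$-dimensional set by half its mean curvature. It is a version of the subsolution property in \cite{AS}.

\begin{definition}[Weak flows]\label{df:flow}
A closed set $\cZ \subset \R^n \times [0,1]$ is a \emph{weak flow} if the following holds. Suppose that $(p_0,t_0) \in \cZ$ with $t_0>0$, that $\vartheta$ is smooth near $(p_0,t_0)$, and that $\vartheta$ restricted to $\cZ \cap \{t \le t_0\}$ has a local maximum there. Then there is a symmetric matrix $S$ such that, at $(p_0,t_0)$,
\[ 0 \le S \le I, \qquad \tr S=n-k, \qquad S\nabla\vartheta=0, \qquad \del_t\vartheta \ge \frac12\tr(S\Hess\vartheta). \]
We write $\widetilde Z_t:=\{p \,|\, (p,t) \in \cZ\}$ and $\widetilde D_t:=d(\cdot,\widetilde Z_t)$, with $d(\cdot,\emptyset)=\infty$.
\end{definition}

\begin{proposition}[Existence of a surviving flow]\label{pr:exist}
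Let $U \subset \R^n$ be open and $f:U \lra \R^k$ be continuous. Then there are $y \in \R^k$ and a weak flow such that $\widetilde Z_0 \cap U \subset f^{-1}(y)$ and $0 \in \widetilde Z_1$.
\end{proposition}

\begin{proof}
If $k=n$, take $\cZ=\{0\} \times [0,1]$. Assume $m:=n-k \ge 1$. After composing with a homeomorphism, $f$ takes values in the open unit ball. For $J \ge 1$ put $h:=1/J$ and $f_J:=\min\{1,J d(\cdot,\R^n \setminus U)\}f$, extended by $0$ to $\R^n$.

We apply Lemma~\ref{lm:BU} with the $Jm$ indices $(i,j)$, $1 \le i \le J$, $1 \le j \le m$, in lexicographic order. At the index $(i,j)$ we use the sphere $\Sph^{k+j-1} \subset \R^{k+j} \subset \R^n$ and the map
\[ F_{i,j}:=\big( f_J(X_J),\langle \xi_{i,j},\xi_{i,1} \rangle,\dots,\langle \xi_{i,j},\xi_{i,j-1} \rangle \big),
 \quad \text{where } X_i:=\sqrt h\sum_{i' \le i}\sum_{j'=1}^m \xi_{i',j'}. \]
For the resulting tree, all martingale differences of $f_J(X_J)$ vanish, so $f_J(X_J)$ is a constant $y_J$. The other components show that $\xi_{i,1},\dots,\xi_{i,m}$ are orthonormal for every $i$ and $\omega$.

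Let $\cZ^J$ be the finite set of all the points $(X_i(\omega),1-ih)$, $0 \le i \le J$. Conditioning on the first $i$ blocks of signs, we see that each $(p,t) \in \cZ^J$ with $t>0$ has a finitely valued random vector $Y$ with
\begin{equation}\label{eq:step}
(p+\sqrt hY,t-h) \in \cZ^J, \qquad \bE Y=0, \qquad |Y|^2=m, \qquad \bE[Y \otimes Y] \le I.
\end{equation}
The last inequality holds since the covariance is an average of the projections $\sum_j\xi_{i+1,j} \otimes \xi_{i+1,j}$. Iterating \eqref{eq:step}, we also find $p'$ with $(p',0) \in \cZ^J$ and $|p-p'|^2 \le mt$.

Pass to a subsequence along which $y_J \to y$, and let $\cZ$ be the set of all subsequential limits of points of $\cZ^J$ as $J \to \infty$. It is closed and contains $(0,1)$. By the last observation, each $p \in \widetilde Z_0 \cap U$ is a limit of points at which $f=y_J$, so $f(p)=y$. (If $|y|=1$, this shows that $\widetilde Z_0 \cap U$ is empty, and we replace $y$ by any value.)

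Let $\vartheta$ be as in Definition~\ref{df:flow}. Subtracting $|p-p_0|^4+(t-t_0)^2$, we make the maximum strict on $\cZ \cap K \cap \{t \le t_0\}$ for a compact neighborhood $K$ of $(p_0,t_0)$. Along a subsequence, take $(p_J,t_J) \in \cZ^J$ tending to $(p_0,t_0)$, and maximize $\vartheta$ over $\cZ^J \cap K \cap \{t \le t_J\}$. The maximizers tend to $(p_0,t_0)$. For large $J$, \eqref{eq:step} and Taylor's formula at a maximizer give, for every value of $Y$,
\[ \sqrt h\langle \nabla\vartheta,Y \rangle+h\Big( \frac12\Hess\vartheta(Y,Y)-\del_t\vartheta \Big) \le O(h^{3/2}). \]
Put $S_J:=\bE[Y \otimes Y]$. Taking the expectation yields $\del_t\vartheta \ge \frac12\tr(S_J\Hess\vartheta)-O(\sqrt h)$. Furthermore, $\langle \nabla\vartheta,Y \rangle$ is bounded, has mean zero and is at most $O(\sqrt h)$. Its second moment $\langle S_J\nabla\vartheta,\nabla\vartheta \rangle$ is therefore $O(\sqrt h)$. Any limit point $S$ of $S_J$ has the required properties.
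\end{proof}

\begin{proposition}[Comparison with the heat flow]\label{pr:heat}
For a weak flow, $0 \le s<t \le 1$, $r>0$ and $x \in \R^n$, we have
\[ \gamma\big\{ x' \,\big|\, \widetilde D_s(x+\sqrt{t-s}\,x')<r \big\}
 \ge \gamma^k\big\{ \zeta \,\big|\, |\widetilde D_t(x)e_1+\sqrt{t-s}\,\zeta|<r \big\}. \]
\end{proposition}

\begin{proof}
By monotone convergence, we may replace $\one_{[0,r)}$ by a smooth, nonincreasing, nonzero function $\varphi \ge 0$ with compact support. Fix $s$ and $\eta>0$, and put
\begin{align*}
q(\rho,t)&:=\int \varphi\big( |\rho e_1+\sqrt{t-s}\,\zeta| \big) \,\gamma^k(d\zeta), \\
w(x,t)&:=\int \varphi\big( \widetilde D_s(x+\sqrt{t-s}\,x') \big) \,\gamma(dx')+\eta\big( |x|^2+(n+1)t \big).
\end{align*}
For $t>s$ we have $\del_tw-\frac12\Delta w=\eta$. The function $q$ is smooth and even in $\rho$, and $2\del_tq=q''+(k-1)q'/\rho$. Also $q'<0$ for $\rho>0$, by Lemma~\ref{lm:slope} and scaling.

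It suffices to prove $q(|x-p|,t)-w(x,t) \le 0$ for all $x$ and all $(p,t) \in \cZ$ with $t \ge s$. This is clear for $t=s$. If it fails, the left hand side attains a positive maximum at some $(x_0,p_0,t_0)$ with $t_0>s$. Put $\rho:=|x_0-p_0|$. Definition~\ref{df:flow} applies to $\vartheta(p,t):=q(\rho,t)-w(x_0+p-p_0,t)$, and gives a matrix $S$ with
\begin{equation}\label{eq:tang}
S\nabla w=0, \qquad \frac12\tr(S\Hess w) \ge \del_tw-\del_tq.
\end{equation}
If $\rho>0$, put $e:=(x_0-p_0)/\rho$. Maximality in $x$ gives
\[ \nabla w=q'e, \qquad \Hess w \ge q''\,e \otimes e+\frac{q'}{\rho}(I-e \otimes e). \]
Thus $Se=0$. Since $I-S \ge 0$ has trace $k$, we obtain
\[ \frac12\tr\big( (I-S)\Hess w \big) \ge \del_tq. \]
The same holds for $\rho=0$, where $\Hess w \ge q''(0,t_0)I$. Adding this to \eqref{eq:tang} yields $\frac12\Delta w \ge \del_tw$, a contradiction.
\end{proof}

After rescaling, we need only the following two properties of the flow.

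\begin{definition}[Comparison families]
A family $(Z_t)_{t \ge 0}$ of nonempty closed subsets of $\R^n$ is a \emph{comparison family} if $D_t:=d(\cdot,Z_t)$ satisfies, for all $s \ge 0$ and $t,r>0$,
\begin{align}
P_t[\varphi_r(D_s)] &\ge (P_t\varphi_r)(D_{s+t}), \label{eq:A} \\
\gamma(D_s<r) &\ge v_k(r). \label{eq:B}
\end{align}
\end{definition}

Integrating in $r$, we may replace $\varphi_r$ in \eqref{eq:A} by any continuous nonincreasing function that tends to $0$ at infinity. By \eqref{eq:B}, the moments of $D_s$ are at most those of $\rho_\Pi$.

\begin{corollary}[Rescaled flow]\label{cr:family}
If a weak flow satisfies $0 \in \widetilde Z_1$, then $Z_t:=\e^t\widetilde Z_{1-\e^{-2t}}$ is a comparison family.
\end{corollary}

\begin{proof}
For \eqref{eq:A}, apply Proposition~\ref{pr:heat} at the point $\e^{-s-t}x$ with the radius $\e^{-s}r$ and the times $1-\e^{-2s}$ and $1-\e^{-2(s+t)}$. These times differ by $\e^{-2s}\sigma_t^2$. For \eqref{eq:B}, apply it at the origin with the times $1-\e^{-2s}$ and $1$. This also shows $Z_s \ne \emptyset$.
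\end{proof}

\section{Small deficit implies small barycenter}\label{sc:dist}

In this and the next section, $(Z_t)_{t \ge 0}$ is a comparison family. We set
\[ G_t:=g_t(D_t), \qquad u_t:=\frac12D_t^2, \qquad \Lambda_t(\rho):=\gamma(D_t<\rho)-v_k(\rho). \]
Then $0 \le \Lambda_t \le 1-v_k$. For a $C^1$-function $\varphi$ whose derivative has polynomial growth, and for any $\Pi$ of rank $k$,
\begin{equation}\label{eq:layer}
\E\varphi(D_t)-\E\varphi(\rho_\Pi)=-\int_0^\infty \varphi'\Lambda_t \,d\rho.
\end{equation}
By \eqref{eq:A} we have $P_tG_s \ge G_{s+t}$. Hence $\E G_t-1=\int |g_t'|\Lambda_t \,d\rho$ is nonnegative and nonincreasing in $t$. Our small parameter will be
\[ \ve:=\E G_1-1. \]

\begin{lemma}[Propagation of the deficit]\label{lm:prop}
For all $r,t>0$, we have
\[ \E G_t-1 \le \e^{r^2/(2\sigma_t^2)}\delta_r(Z_0), \qquad \E G_t-1 \le \delta_0(Z_0). \]
In particular, $\ve \le \e^{r^2}\delta_r(Z_0)$ and $\ve \le \delta_0(Z_0)$.
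\end{lemma}

\begin{proof}
By \eqref{eq:A} and \eqref{eq:layer},
\[ \delta_r(Z_0)=\E\varphi_r(D_0)-1 \ge \E(P_t\varphi_r)(D_t)-1=-\int_0^\infty (P_t\varphi_r)'\Lambda_t \,d\rho. \]
Lemma~\ref{lm:slope} gives the first inequality, and letting $r \to 0$ gives the second.
\end{proof}

\begin{lemma}[Distribution of $u_t$]\label{lm:law}
Fix $t \ge 1$. For $h \in C^1([0,\infty))$, we have
\begin{equation}\label{eq:law}
|\E h(u_t)-\E h(u_\Pi)| \le \frac{\ve}{a_t}\sup_{s \ge 0}|h'(s)|\e^{a_ts}.
\end{equation}
Moreover, $\E u_t$ and $\Var(u_t)$ tend to $k/2$ as $\ve \to 0$, at a rate depending only on $k$ and $t$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:layer} and $\int |g_t'|\Lambda_t \,d\rho \le \ve$. For the second, apply \eqref{eq:layer} to $\rho^2$ and $\rho^4$. The integral over $[0,\rho_0]$ is at most $C(k,t,\rho_0)\ve$. The rest is uniformly small for large $\rho_0$, since $\Lambda_t \le 1-v_k$.
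\end{proof}

A translated subspace moves away from the origin at the rate $\e^t$ under the rescaled flow. The next lemma rules out such a translation by looking at the flow at a late time.

\begin{lemma}[Small barycenter]\label{lm:bary}
If $t \ge 1$ and $\ve \le 1$, then $|\E[xG_t]| \le C\sqrt\ve$.
\end{lemma}

\begin{proof}
Put $\beta:=\E[xG_t]$. For $\tau \ge 0$, we have
\[ P_\tau G_t=\E G_t+\e^{-\tau}\langle \beta,x \rangle+\mathsf{R}, \qquad
 \|\mathsf{R}\|_2 \le \e^{-2\tau}\|G_t\|_2 \le C\e^{-2\tau}. \]
On the other hand, $P_\tau G_t \ge G_{t+\tau} \ge 1-a_{t+\tau}u_{t+\tau}$ and $a_{t+\tau} \le \e^{-2\tau}$. Therefore
\[ -\e^{-\tau}\langle \beta,x \rangle \le \ve+\e^{-2\tau}u_{t+\tau}+|\mathsf{R}|. \]
Integrating the positive part and using $\E u_{t+\tau} \le k/2$, we find $|\beta| \le C(\ve\e^\tau+\e^{-\tau})$. Choose $\e^{-\tau}=\sqrt\ve$, or let $\tau \to \infty$ if $\ve=0$.
\end{proof}

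\section{Reverse Poincar\'e inequality and closeness to a subspace}\label{sc:quad}

We now prove the core estimate. Lemma~\ref{lm:law} gives an error of order $\ve$ only for test functions with a decaying derivative. For this reason we work with a bounded function of $u_t$ in place of $u_t$ itself.

\begin{proposition}[Closeness at a fixed time]\label{pr:core}
There is $T=T(k) \ge 1$ with the following property. For every comparison family, there is an orthogonal projection $\Pi$ of rank $k$ such that
\[ \|G_T-g_T(\rho_\Pi)\|_2^2 \le C\ve. \]
\end{proposition}

\begin{proof}
We will choose $T$ large, so that $b:=a_T$ is small in terms of $k$. In this proof, $C$ is independent of $b$, while $C_b$ may depend on $k$ and $b$. Since $0 \le g_T \le \sigma_1^{-k}$, the claim is trivial when $\ve$ is bounded below. We may thus assume that $\ve$ is small in terms of $k$ and $b$. Put
\[ u:=u_T, \qquad \Phi(s):=\frac{1-\e^{-bs}}{b}, \qquad W:=\Phi(u)=\frac{1-\sigma_T^kG_T}{b}. \]
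As $u$ is half a squared distance, $|\nabla u|^2=2u$ almost everywhere. We have $|W-u| \le bu^2$ and $|\nabla W-\nabla u| \le bu\sqrt{2u}$. The moment bounds therefore give
\begin{equation}\label{eq:Wu}
\|W-u\|_{H^1} \le Cb, \qquad \|\Phi(u_\Pi)-u_\Pi\|_{H^1} \le Cb,
\end{equation}
the latter for every $\Pi$ of rank $k$. Lemma~\ref{lm:bary} shows
\begin{equation}\label{eq:W1}
\|W^{(1)}\|_2 \le C_b\sqrt\ve.
\end{equation}

\begin{step}[Choice of $\Pi$]
For small $\ve$, Lemma~\ref{lm:law}, \eqref{eq:Wu} and \eqref{eq:W1} yield
\[ \Big| \E u-\frac k2 \Big|+\Big| \Var(u)-\frac k2 \Big| \le b^2, \qquad \|u^{(1)}\|_2 \le Cb. \]
It follows that
\[ \sum_{j \ge 1}(j-2)\|u^{(j)}\|_2^2=\E|\nabla u|^2-2\Var(u)=2\E u-2\Var(u) \le 2b^2. \]
Since $1+j \le 4(j-2)$ for $j \ge 3$, we obtain $\|u-u^{(0)}-u^{(2)}\|_{H^1} \le Cb$. Write $W^{(2)}=q_A$. By \eqref{eq:Wu},
\begin{equation}\label{eq:rough0}
\Big\| u-\frac k2-q_A \Big\|_{H^1} \le Cb.
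\end{equation}
In particular $\big| |A|-\sqrt k \big| \le Cb$, because $\|\nabla u\|_2^2=2\E u$.

Substituting \eqref{eq:rough0} into $|\nabla u|^2=2u$ shows that the polynomial $|Ax|^2-k-2q_A$ has $L^1$-norm at most $Cb$. Its second Hermite component is $2q_{A^2-A}$. Hence $|A^2-A| \le Cb$ by \eqref{eq:L1L2}.

Let $\Pi$ be the spectral projection of $A$ for the interval $(1/2,\infty)$. Then $|A-\Pi| \le 2|A^2-A| \le Cb$. The rank of $\Pi$ is the integer $|\Pi|^2$, so it equals $k$ when $b$ is small. Set
\[ W_\Pi:=\Phi(u_\Pi), \qquad V:=W-W_\Pi. \]
From \eqref{eq:Wu} and \eqref{eq:rough0} we get the rough estimate
\begin{equation}\label{eq:rough}
\|V\|_{H^1} \le Cb.
\end{equation}
By symmetry, $W_\Pi^{(1)}=0$ and $W_\Pi^{(2)}$ is a multiple of $q_\Pi$. Therefore $V^{(2)}=q_{A'}$ for a matrix $A'$ that commutes with $\Pi$. Moreover, by \eqref{eq:law} and \eqref{eq:W1},
\begin{equation}\label{eq:low}
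\|V^{(0)}\|_2^2+\|V^{(1)}\|_2^2 \le C_b\ve.
\end{equation}
\end{step}

\begin{step}[Reverse Poincar\'e inequality]
We claim that
\begin{equation}\label{eq:revP}
\|\nabla V\|_2^2 \le \lambda\|V\|_2^2+C_b\ve, \qquad \lambda:=2+(k+2)b.
\end{equation}
Define $\Xi$ on $[0,1/b)$ by $\Xi(0)=0$ and $\Xi'(\Phi(s))=\e^{-bs}(2(1+b)s-k)$. Then \eqref{eq:model} gives $-\Delta_\gamma W_\Pi=\Xi'(W_\Pi)$, and
\[ \Xi''(\Phi(s))=\lambda-2b(1+b)s \le \lambda. \]
Hence $\Xi(W)-\Xi(W_\Pi) \le \Xi'(W_\Pi)V+\lambda V^2/2$. Integrating by parts, we obtain
\begin{align*}
\|\nabla V\|_2^2
&=\|\nabla W\|_2^2-\|\nabla W_\Pi\|_2^2-2\E[\Xi'(W_\Pi)V] \\
&\le \E\big[ |\nabla W|^2-2\Xi(W) \big]-\E\big[ |\nabla W_\Pi|^2-2\Xi(W_\Pi) \big]+\lambda\|V\|_2^2.
\end{align*}
The two brackets are $h(u)$ and $h(u_\Pi)$ for the same function $h(s)=2s\e^{-2bs}-2\Xi(\Phi(s))$. Its derivative is $\e^{-2bs}$ times an affine function. Thus \eqref{eq:law} proves \eqref{eq:revP}.

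In terms of Hermite components, \eqref{eq:revP} reads $\sum_j(j-\lambda)\|V^{(j)}\|_2^2 \le C_b\ve$. We take $b$ so small that $\lambda \le 5/2$. Then $j-\lambda \ge (1+j)/8$ for $j \ge 3$. Together with \eqref{eq:low}, this shows that $V^\sharp:=V-V^{(2)}$ satisfies
\begin{equation}\label{eq:sharp}
\|V^\sharp\|_{H^1}^2 \le Cb\|V^{(2)}\|_2^2+C_b\ve.
\end{equation}
\end{step}

\begin{step}[The quadratic component]
It remains to bound $V^{(2)}$, for which we linearize the equation $|\nabla u|^2=2u$. Define $\Gamma$ by $\Gamma(\Phi(s))=2s\e^{-2bs}$. Then $|\nabla W|^2=\Gamma(W)$ and $|\nabla W_\Pi|^2=\Gamma(W_\Pi)$. Subtracting these gives
\[ 2\e^{-bu_\Pi}\langle \Pi x,\nabla V \rangle+|\nabla V|^2=\Gamma(W)-\Gamma(W_\Pi). \]
Note that $\Gamma'(\Phi(s))=(2-4bs)\e^{-bs}$ differs from $2$ by at most $6bs$. Setting $\cT F:=\langle \Pi x,\nabla F \rangle-F$, we deduce from the mean value theorem that
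\[ |\cT V| \le \frac12|\nabla V|^2+3b(u+u_\Pi)|V|+bu_\Pi\rho_\Pi|\nabla V|. \]
By the Cauchy--Schwarz inequality and \eqref{eq:rough}, $\|\cT V\|_1 \le Cb\|V\|_{H^1}$. We also have $\|\cT V^\sharp\|_1 \le C\|V^\sharp\|_{H^1}$, since $\|\rho_\Pi\|_2=\sqrt k$.

As $A'$ commutes with $\Pi$, the second Hermite component of $\cT V^{(2)}$ is $q_{(2\Pi-I)A'}$. It has the same $L^2$-norm as $V^{(2)}$, because $2\Pi-I$ is orthogonal. Hence \eqref{eq:L1L2} and \eqref{eq:sharp} yield
\[ \|V^{(2)}\|_2 \le 9\|\cT V^{(2)}\|_1 \le Cb\|V^{(2)}\|_2+C\|V^\sharp\|_{H^1}
 \le C\sqrt b\,\|V^{(2)}\|_2+C_b\sqrt\ve. \]
We finally fix $b=b(k)$ so that $C\sqrt b \le 1/2$. Then $\|V^{(2)}\|_2^2 \le C_b\ve$, and $\|V\|_{H^1}^2 \le C_b\ve$ by \eqref{eq:sharp}. Since $G_T-g_T(\rho_\Pi)=-b\sigma_T^{-k}V$, the proof is complete. \qedhere
\end{step}
\end{proof}

\section{Quantitative waist inequality}\label{sc:main}

We have to carry Proposition~\ref{pr:core} back from time $T$ to time $0$. The semigroup cannot be inverted continuously, but it can be moved onto a test function. The point of the next lemma is that, for a radial test function, the error is of order $\ve$ rather than $\sqrt\ve$.

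Let $T$ and $\Pi$ be as in Proposition~\ref{pr:core}, and put $L:=\ker\Pi$ and $\chi:=g_T^2$.

\begin{lemma}[Radial test function]\label{lm:test}
If $w$ is a nonincreasing $C^1$-function with $|w'| \le M|(\sqrt{g_T})'|$, then
\[ \E\big[ \big( w(\rho_\Pi)-w(D_T) \big)\chi(\rho_\Pi) \big] \le CM\ve. \]
\end{lemma}

\begin{proof}
Put $\Upsilon(\rho):=\int_0^\rho w'\chi \,ds$. Since $w$ and $\chi$ are monotone,
\[ \big( w(\rho_\Pi)-w(D_T) \big)\chi(\rho_\Pi)
 \le \Upsilon(\rho_\Pi)-\Upsilon(D_T)+|w(\rho_\Pi)-w(D_T)|\,|\chi(\rho_\Pi)-\chi(D_T)|. \]
The function $\Upsilon$ is nonincreasing, so $\E\Upsilon(\rho_\Pi) \le \E\Upsilon(D_T)$ by \eqref{eq:B}. With $\alpha:=g_T(\rho_\Pi)$ and $\beta:=G_T$, the last term is at most
\[ M|\sqrt\alpha-\sqrt\beta|\,|\alpha^2-\beta^2| \le M(\sqrt\alpha+\sqrt\beta)(\alpha-\beta)^2 \le CM(\alpha-\beta)^2. \]
Proposition~\ref{pr:core} concludes the proof.
\end{proof}

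The lemma applies to $w=g_T$ with $M=C$. By Lemma~\ref{lm:slope}, it also applies to $w=P_T\varphi_r$ for $r \le R$, with $M=C(k,R)$.

For $s \in [0,T]$, put $\psi_s:=P_{T-s}\chi$. Since $\chi$ is a multiple of $g_{T'}$ for some $T'=T'(k)$, the function $\psi_s$ is the same multiple of $g_{T'+T-s}$. Hence $\psi_s$ is decreasing, $\psi_s \le C$, and
\begin{equation}\label{eq:psi}
|\psi_s(\rho)-\psi_s(r)| \ge c(k,R)\min\{|\rho^2-r^2|,1\} \qquad (\rho \ge 0,\ 0<r \le R).
\end{equation}
Because $\psi_s$ is decreasing, every Borel set $A \subset \R^n$ satisfies
\begin{equation}\label{eq:bath}
\int_{A \triangle B(L,r)} |\psi_s(\rho_\Pi)-\psi_s(r)| \,d\gamma
 =\E\big[ (\one_{B(L,r)}-\one_A)\psi_s(\rho_\Pi) \big]+\psi_s(r)\big( \gamma(A)-v_k(r) \big).
\end{equation}

\begin{proposition}[Stability for comparison families]\label{pr:stab}
Let $(Z_t)_{t \ge 0}$ be a comparison family, let $L$ be as above, and let $Z \supset Z_0$ be closed. Then we have the following.
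\begin{enumerate}[{\rm (i)}]
\item For $0<r \le R$,
\[ \int_{B(Z,r) \triangle B(L,r)} \min\big\{ |d(x,L)^2-r^2|,1 \big\} \,\gamma(dx) \le C(k,R)v_k(r)\delta_r(Z). \]
\item $\displaystyle \int_L d(x,Z) \,\gamma_L(dx) \le C\sqrt{\delta_0(Z)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) We use the symmetry of $P_T$, then \eqref{eq:A}, and then Lemma~\ref{lm:test}:
\begin{align*}
\E[\varphi_r(D_0)\psi_0(\rho_\Pi)]
&\ge \E[(P_T\varphi_r)(D_T)\chi(\rho_\Pi)] \\
&\ge \E[(P_T\varphi_r)(\rho_\Pi)\chi(\rho_\Pi)]-C(k,R)\ve \\
&=\E[\varphi_r(\rho_\Pi)\psi_0(\rho_\Pi)]-C(k,R)\ve.
\end{align*}
Note that $B(Z,r) \supset B(Z_0,r)$, and $\ve \le \e^{R^2}\delta_r(Z)$ by Lemma~\ref{lm:prop}. For $A=B(Z,r)$ and $s=0$, the right hand side of \eqref{eq:bath} is thus at most $C(k,R)v_k(r)\delta_r(Z)$. Now (i) follows from \eqref{eq:psi}.

(ii) Put $\delta:=\delta_0(Z)$, which we may assume to be finite. Fix $s \in (0,1]$ and put $\sigma:=\sigma_s$. Arguing as in (i) with $P_{T-s}G_s \ge G_T$, we have
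\[ \E\big[ \big( g_s(\rho_\Pi)-G_s \big)\psi_s(\rho_\Pi) \big] \le C\ve. \]
Take $A=B(Z_s,r)$ in \eqref{eq:bath}, multiply by $|g_s'(r)|$, and integrate in $r$. By Lemma~\ref{lm:prop}, we obtain
\[ \int_0^\infty |g_s'(r)| \int_{B(Z_s,r) \triangle B(L,r)} |\psi_s(\rho_\Pi)-\psi_s(r)| \,d\gamma \,dr
 \le C\ve+C(\E G_s-1) \le C\delta. \]
For $r \in [2\sigma,3\sigma]$, the symmetric difference contains the set $\{\rho_\Pi<\sigma,\ D_s \ge 3\sigma\}$. On this set the integrand is at least $c\sigma^2$ by \eqref{eq:psi}. Since $g_s(2\sigma)-g_s(3\sigma) \ge c\sigma^{-k}$, the set has measure at most $C\delta\sigma^{k-2}$. As $D_s$ is $1$-Lipschitz, it contains $x+z$ whenever $x \in L$, $D_s(x) \ge 4\sigma$, $z \perp L$ and $|z|<\sigma$. Using $v_k(\sigma) \ge c\sigma^k$, we conclude that
\begin{equation}\label{eq:Ds}
\gamma_L(D_s \ge 4\sigma) \le C\delta\sigma^{-2}.
\end{equation}

Next we pass from $D_s$ to $D_0$. Let $X$ and $N$ be independent random vectors with laws $\gamma_L$ and $\gamma$. Then $X':=\e^{-s}X+\sigma(I-\Pi)N$ has the law $\gamma_L$, and
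\[ D_0(X') \le D_0(\e^{-s}X+\sigma N)+\sigma|\Pi N|. \]
Condition on a value of $X$ with $D_s(X)<4\sigma$. By \eqref{eq:A}, the first term on the right is stochastically dominated by $\sigma(4+|\zeta|)$, where $\zeta$ has the law $\gamma^k$. The conditional sixth moment of $D_0(X')$ is hence at most $C\sigma^6$. Together with \eqref{eq:Ds}, this gives
\[ \gamma_L(D_0>\rho) \le C\big( \delta\sigma^{-2}+\sigma^6\rho^{-6} \big) \]
for all $\rho>0$ and $\sigma \in (0,\sigma_1]$. The same bound holds for $\sigma>\sigma_1$. Indeed, $D_0((I-\Pi)N) \le D_0(N)+|\Pi N|$ and \eqref{eq:B} imply $\int_L D_0^6 \,d\gamma_L \le C$.

Choose $\sigma^8=\delta\rho^6$, or let $\sigma \to 0$ if $\delta=0$. We find $\gamma_L(D_0>\rho) \le C(\sqrt\delta/\rho)^{3/2}$. Integrating in $\rho$ and using $d(\cdot,Z) \le D_0$ proves (ii).
\end{proof}

\begin{theorem}[Quantitative waist inequality]\label{th:main}
Let $1 \le k \le n$ and let $f:\R^n \lra \R^k$ be continuous. Then there are a fiber $Z$ of $f$ and a linear subspace $L$ of codimension $k$ such that $\delta_r(Z) \ge 0$ for all $r>0$,
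\begin{equation}\label{eq:main0}
\int_L d(x,Z) \,\gamma_L(dx) \le C(k)\sqrt{\delta_0(Z)},
\end{equation}
and, whenever $0<r \le R$ and $\delta_r(Z) \le 1$,
\begin{equation}\label{eq:mainr}
\gamma\big( B(Z,r) \,\triangle\, B(L,r) \big) \le C(k,R)\frac{v_k(r)}{r}\sqrt{\delta_r(Z)}.
\end{equation}
\end{theorem}

\begin{proof}
Proposition~\ref{pr:exist} and Corollary~\ref{cr:family} give a comparison family with $Z_0$ contained in a fiber $Z$. Then $\delta:=\delta_r(Z) \ge 0$ by \eqref{eq:B}, and \eqref{eq:main0} is Proposition~\ref{pr:stab}(ii).

For $\tau \in (0,1]$, the set $\{|\rho_\Pi-r|<\tau r\}$ has measure at most $C(k,R)\tau v_k(r)$. Outside it, $|\rho_\Pi^2-r^2| \ge \tau r^2$. Proposition~\ref{pr:stab}(i) thus implies
\[ \gamma\big( B(Z,r) \,\triangle\, B(L,r) \big) \le C(k,R)v_k(r)\Big( \tau+\frac{\delta}{\tau r^2} \Big). \]
If $\sqrt\delta \le r$, we take $\tau=\sqrt\delta/r$ (or let $\tau \to 0$ if $\delta=0$). Otherwise we use the trivial bound $(2+\delta)v_k(r) \le 3v_k(r)$.
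\end{proof}

\begin{corollary}[Rigidity]\label{cr:rigid}
If $\gamma(B(f^{-1}(y),r)) \le v_k(r)$ holds for some $r>0$ and all $y \in \R^k$, then some fiber of $f$ is a linear subspace of codimension $k$.
\end{corollary}

\begin{proof}
By \eqref{eq:mainr}, $B(Z,r)$ and $B(L,r)$ agree up to a null set. A point of $Z \setminus L$ would produce an open subset of $B(Z,r) \setminus B(L,r)$, so $Z \subset L$. If $p \in L \setminus Z$, then the points near $p+z$, with $z \perp L$ and $|z|$ slightly less than $r$, lie in $B(L,r) \setminus B(Z,r)$. Hence $Z=L$.
\end{proof}

\section{Applications on the sphere}\label{sc:sph}

In this section the ambient Euclidean space is $\R^{n+1}$, and $m:=n+1-k \ge 1$. For a closed set $\Sigma \subset \Sph^n$, put
\[ \Theta(\Sigma):=\limsup_{r \to 0}\frac{\vol(B(\Sigma,r))}{\vol(B(\Sph^{n-k},r))}, \]
where neighborhoods are taken in $\Sph^n$. For a smooth closed submanifold of codimension $k$, we have $\Theta(\Sigma)=\vol(\Sigma)/\vol(\Sph^{n-k})$. Let $\cC$ be the cone over $\Sigma$, including the origin. Then
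\begin{equation}\label{eq:cone}
d(x,\cC)=|x|\sin\min\Big\{ d\Big( \frac{x}{|x|},\Sigma \Big),\frac\pi2 \Big\}, \qquad
 \limsup_{r \to 0}\delta_r(\cC) \le \Theta(\Sigma)-1.
\end{equation}
To see the inequality, compare $B(\cC,r)$ with the tube around a subspace on each sphere $\{|x|=\rho\}$ with $\rho \ge Mr$, for a large $M$. The remaining ball has measure $O(r^{n+1})=o(v_k(r))$.

\subsection{Waist of the sphere}

\begin{theorem}[Quantitative waist of the sphere]\label{th:sphere}
Let $1 \le k \le n$ and let $f:\Sph^n \lra \R^k$ be continuous. Then there are a fiber $\Sigma$ and a great subsphere $\Sigma_0$ of dimension $n-k$ such that
\[ \Theta(\Sigma) \ge 1+c(k)(n-k+1)\bigg( \frac{1}{\vol(\Sigma_0)}\int_{\Sigma_0} d(x,\Sigma) \,d\!\vol \bigg)^2. \]
\end{theorem}

\begin{proof}
Apply Proposition~\ref{pr:exist} to $f(x/|x|)$ on $\R^{n+1} \setminus \{0\}$. We obtain a comparison family with $Z_0$ contained in the cone $\cC$ over a fiber $\Sigma$. This fiber is nonempty by \eqref{eq:B} and \eqref{eq:cone}. Proposition~\ref{pr:stab}(ii) gives $L$ with $\int_L d(x,\cC) \,d\gamma_L \le C\sqrt{\Theta(\Sigma)-1}$. Take $\Sigma_0:=L \cap \Sph^n$, and use $d(x,\cC) \ge |x|\,d(x/|x|,\Sigma)/\pi$ and $\int_L |x| \,d\gamma_L \ge c\sqrt m$.
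\end{proof}

\subsection{Volume gap for minimal submanifolds}

\begin{theorem}[Dimension-free volume gap]\label{th:gap}
For every $k \ge 1$ there is $\eta(k)>0$ with the following property. If $n>k$ and $\Sigma \subset \Sph^n$ is a closed embedded minimal submanifold of codimension $k$ with $\vol(\Sigma) \le (1+\eta(k))\vol(\Sph^{n-k})$, then $\Sigma$ is a great subsphere.
\end{theorem}

\begin{proof}
Assume $\Theta(\Sigma) \le 1+\delta$ with $0<\delta \le \e^{-4}$. We show that $\Sigma$ lies in a hyperplane if $\delta$ is small in terms of $k$. The theorem then follows by induction on $k$.

The cone $\cC$ is minimal and has dimension $m \ge 2$. The measure
\[ \mu:=(2\pi)^{-m/2}\e^{-|x|^2/2}\,\cH^m|_{\cC} \]
has mass $\Theta(\Sigma)$. The coordinate functions on $\Sigma$ are eigenfunctions with eigenvalue $m-1$, so $\Sigma$ and $\mu$ have barycenter $0$. Let $\lambda$ be the smallest eigenvalue of $\int x \otimes x \,d\mu$. We must prove $\lambda=0$.

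\setcounter{step}{0}
\begin{step}[$\lambda$ is small]
We first check that $\cC \times [0,1]$ is a weak flow. At a local maximum as in Definition~\ref{df:flow}, we have $\del_t\vartheta \ge 0$. Away from the origin, take for $S$ the projection onto the tangent space of $\cC$. Then $S\nabla\vartheta=0$, and $\tr(S\Hess\vartheta)=\Delta_{\cC}\vartheta \le 0$ by minimality.

At the origin, $\langle \nabla\vartheta,\omega \rangle \le 0$ for all $\omega \in \Sigma$. Since $\Sigma$ has barycenter $0$, equality holds, and so $\Hess\vartheta(\omega,\omega) \le 0$. Take for $S$ the average over $\Sigma$ of $m\,\omega \otimes \omega$. By the eigenvalue equation, $S$ is the average of the projections onto $T_\omega\cC$. It therefore has all the required properties.

Thus $Z_t \equiv \cC$ is a comparison family. As $r \to 0$, the measures $v_k(r)^{-1}\gamma|_{B(\cC,r)}$ converge to $\mu$ locally away from the origin. Proposition~\ref{pr:stab}(i) and \eqref{eq:cone} hence give
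\[ \int \min\{\rho_\Pi^2,1\} \,d\mu \le C\delta. \]
Let $z(x):=\langle x,e \rangle$ for a unit vector $e \perp L$. On $\cC$, the function $z$ is harmonic and homogeneous of degree $1$. Integration by parts gives
\[ \int z^2 \,d\mu=\int |\nabla z|^2 \,d\mu \le 2, \qquad \int z^4 \,d\mu=3\int z^2|\nabla z|^2 \,d\mu \le 6. \]
Since $\mu(|z|>1) \le C\delta$, the Cauchy--Schwarz inequality yields $\lambda \le \int z^2 \,d\mu \le C\sqrt\delta$.
\end{step}

\begin{step}[$\lambda$ is zero or close to $1$]
Now let $z(x):=\langle x,e \rangle$ for a unit eigenvector $e$ of $\lambda$. Let $M_t(x,x')$ be the symmetric kernel of $P_t$ with respect to $\gamma^{n+1}$, and put
\begin{align*}
K_tF(x)&:=\sigma_t^k\int M_t(x,x')F(x') \,\mu(dx') \\
&=(2\pi\sigma_t^2)^{-m/2}\int_{\cC} F(x')\e^{-|x'-\e^{-t}x|^2/(2\sigma_t^2)} \,\cH^m(dx').
\end{align*}
We use two standard consequences of the monotonicity formula (see \cite[\S17]{Si}). First, $\cH^m(\cC \cap B(p,\rho)) \le \Theta(\Sigma)\omega_m\rho^m$ for all $p$ and $\rho$, where $\omega_m$ is the volume of the unit ball in $\R^m$. Second, $\int_{\cC \cap B(p,\rho)}F \,d\cH^m \ge \omega_m\rho^mF(p)$ for $p \in \cC$ and smooth convex $F \ge 0$. Integrating in $\rho$, we get
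\[ K_t1 \le 1+\delta, \qquad K_tF(x) \ge F(\e^{-t}x) \quad (x \in \cC). \]
Apply the latter to $F=(z+\kappa z(x))^2$ with $\kappa:=\delta^{-1/2}$, and integrate in $x$. Since $K_t$ is symmetric on $L^2(\mu)$,
\[ (\e^{-t}+\kappa)^2\lambda \le (1+\kappa^2)(1+\delta)\lambda+2\kappa\int zK_tz \,d\mu. \]
This gives the first of the following inequalities, and Schur's test gives the second:
\begin{equation}\label{eq:K}
(\e^{-t}-2\sqrt\delta)\lambda \le \int zK_tz \,d\mu \le 2\lambda.
\end{equation}

The quantity $I(t):=\sigma_t^{-k}\int zK_tz \,d\mu$ is the squared $L^2(\gamma^{n+1})$-norm of the function $\int M_{t/2}(x,\cdot)z(x) \,\mu(dx)$. Its Hermite expansion shows that $I(t)=\sum_j\e^{-jt}c_j$ with $c_j \ge 0$ independent of $t$. Here
\[ c_0=\bigg( \int z \,d\mu \bigg)^2=0, \qquad c_1=\bigg| \int xz \,d\mu \bigg|^2=\lambda^2. \]
For $t \ge 1$, \eqref{eq:K} therefore implies
\[ (\e^{-t}-2\sqrt\delta)\lambda \le I(t) \le \e^{-t}\lambda^2+\e^{-2(t-1)}I(1) \le \e^{-t}\lambda^2+C\e^{-2t}\lambda. \]
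Taking $\e^{-t}=\delta^{1/4}$, we see that either $\lambda=0$ or $\lambda \ge 1-C\delta^{1/4}$. For small $\delta$, Step~1 excludes the second alternative. \qedhere
\end{step}
\end{proof}

We end with the optimality of Theorem~\ref{th:main} and some questions that it leaves open.

\begin{remark}\label{rm:main}
\begin{enumerate}[(a)]
\item
The square root cannot be improved. For small $\eta>0$, consider $f(z,s):=z-\eta(\cos s)e_1$ on $\R^k \times \R$. It is $\sqrt{1+\eta^2}$-Lipschitz, so every fiber $Z=f^{-1}(y)$ satisfies
\[ \{|f-y|<r\} \subset B(Z,r) \subset \big\{ |f-y|<r\sqrt{1+\eta^2} \big\}. \]
Centered balls have the largest Gaussian measure, hence $\delta_r(Z) \le C\eta^2$ for all $y$ and $r$.

The set $B(L,1)$ is centrally symmetric. The slices of $\{|f-y|<1\}$ and of its reflection are unit balls centered at $\pm(y+\eta(\cos s)e_1)$. Thus the left hand side of \eqref{eq:mainr} with $r=1$ is at least $c\eta$, for all $y$ and $L$.

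Similarly, $d(x,Z)+d(-x,Z)$ dominates both $c|y+\eta(\cos s)e_1|$ and $c|z|$ at $x=(z,s)$. Use the first bound for lines $L$ close to the $s$-axis, and the second for the others. The left hand side of \eqref{eq:main0} is then at least $c\eta$ as well.

\item
With higher moments in place of the sixth, the proof of \eqref{eq:main0} bounds the $L^p(\gamma_L)$-norm of $d(\cdot,Z)$ for every $p<2$. We do not know whether $p=2$ is admissible.

\item
Our constants depend on $k$, mainly through the choice of $T$ in Proposition~\ref{pr:core}. It would be interesting to remove this dependence from \eqref{eq:main0} and from Theorem~\ref{th:gap}.

\item
Section~\ref{sc:quad} relies on the Hermite decomposition, and so does not extend directly to weighted manifolds. A curved version in the spirit of \cite{MO1} should show that a small deficit forces $k$ almost Gaussian directions. We have not proved such a statement.
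\end{enumerate}
\end{remark}

{\small
\begin{thebibliography}{CFMP}

\bibitem[AS]{AS} L.~Ambrosio and H.~M.~Soner, Level set approach to mean curvature flow in arbitrary codimension. J. Differential Geom. {\bf 43} (1996), 693--737.

\bibitem[BL]{BL} D.~Bakry and M.~Ledoux, L\'evy--Gromov's isoperimetric inequality for an infinite dimensional diffusion generator. Invent. Math. {\bf 123} (1996), 259--281.

\bibitem[BBJ]{BBJ} M.~Barchiesi, A.~Brancolini and V.~Julin, Sharp dimension free quantitative estimates for the Gaussian isoperimetric inequality. Ann. Probab. {\bf 45} (2017), 668--697.

\bibitem[BJ]{BJ} M.~Barchiesi and V.~Julin, Robustness of the Gaussian concentration inequality and the Brunn--Minkowski inequality. Calc. Var. Partial Differential Equations {\bf 56} (2017).

\bibitem[BF]{BF} J.~Bertrand and M.~Fathi, Stability of eigenvalues and observable diameter in RCD$(1,\infty)$ spaces. arXiv:2107.05324.

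\bibitem[BE]{BE} G.~Bianchi and H.~Egnell, A note on the Sobolev inequality. J. Funct. Anal. {\bf 100} (1991), 18--24.

\bibitem[CMM]{CMM} F.~Cavalletti, F.~Maggi and A.~Mondino, Quantitative isoperimetry \`a la Levy--Gromov. Comm. Pure Appl. Math. {\bf 72} (2019), 1631--1677.

\bibitem[CLY]{CLY} S.-Y.~Cheng, P.~Li and S.-T.~Yau, Heat equations on minimal submanifolds and their applications. Amer. J. Math. {\bf 106} (1984), 1033--1065.

\bibitem[CFMP]{CFMP} A.~Cianchi, N.~Fusco, F.~Maggi and A.~Pratelli, On the isoperimetric deficit in Gauss space. Amer. J. Math. {\bf 133} (2011), 131--186.

\bibitem[Ci]{Ci} K.~J.~Ciosmak, Leaves decompositions in Euclidean spaces and optimal transport of vector measures. arXiv:1905.02182.

\bibitem[El]{El} R.~Eldan, A two-sided estimate for the Gaussian noise stability deficit. Invent. Math. {\bf 201} (2015), 561--624.

\bibitem[Gr]{Gr} M.~Gromov, Isoperimetry of waists and concentration of maps. Geom. Funct. Anal. {\bf 13} (2003), 178--215.

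\bibitem[IW]{IW} T.~Ilmanen and B.~White, Sharp lower bounds on density for area-minimizing cones. Camb. J. Math. {\bf 3} (2015), 1--18.

\bibitem[Ja]{Ja} S.~Janson, Gaussian Hilbert spaces. Cambridge University Press, 1997.

\bibitem[KV]{KV} R.~Karasev and A.~Volovikov, Waist of the sphere for maps to manifolds. arXiv:1102.0647.

\bibitem[Kl1]{Kl1} B.~Klartag, Needle decompositions in Riemannian geometry. Mem. Amer. Math. Soc. {\bf 249} (2017).

\bibitem[Kl2]{Kl2} B.~Klartag, Convex geometry and waist inequalities. Geom. Funct. Anal. {\bf 27} (2017), 130--164.

\bibitem[Kl3]{Kl3} B.~Klartag, Eldan's stochastic localization and tubular neighborhoods of complex-analytic sets. J. Geom. Anal. {\bf 28} (2018), 2008--2027.

\bibitem[MO1]{MO1} C.~H.~Mai and S.~Ohta, Quantitative estimates for the Bakry--Ledoux isoperimetric inequality. arXiv:1910.13686.

\bibitem[MO2]{MO2} C.~H.~Mai and S.~Ohta, Quantitative estimates for the Bakry--Ledoux isoperimetric inequality.~II. arXiv:2203.03766.

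\bibitem[Me]{Me} Y.~Memarian, On Gromov's waist of the sphere theorem. J. Topol. Anal. {\bf 3} (2011), 7--36.

\bibitem[MN]{MN} E.~Mossel and J.~Neeman, Robust dimension free isoperimetry in Gaussian space. Ann. Probab. {\bf 43} (2015), 971--991.

\bibitem[Si]{Si} L.~Simon, Lectures on geometric measure theory. Australian National University, Canberra, 1983.

\bibitem[ST]{ST} H.~M.~Soner and N.~Touzi, A stochastic representation for mean curvature type geometric flows. Ann. Probab. {\bf 31} (2003), 1145--1165.

\end{thebibliography}
}

\end{document}
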